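\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ma}{\mathbf}
\newcommand{\mcal}{\mathcal}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\rho}{\varrho}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\meas}{meas}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{vojta}{Vojta's inequality}

\begin{document}

\title{The divisor problem for binary quintic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N37 (11N35, 11J97)}

\begin{abstract}
We obtain an asymptotic formula for the sum of the divisor function over
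the values of any separable binary quintic form with a rational linear
factor. The main step is a large sieve inequality for the roots of
polynomial congruences of arbitrary degree. We deduce it from Vojta's
height inequality, for which we rely on a recent preprint of OpenAI.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\ZZ[x_1,x_2]$ be a binary form with non-zero discriminant, and let
$\tau$ be the divisor function, extended by $\tau(-n)=\tau(n)$ and
$\tau(0)=0$. The divisor problem for $F$ asks for an asymptotic formula for
$$
T(X;F)=\sum_{1\leq x_1,x_2\leq X}\tau(F(x_1,x_2)).
$$
The hyperbola method calls for information about the congruence
$F(x_1,x_2)\equiv 0 \pmod d$ for $d$ as large as $X^{(\deg F)/2}$. The
primitive solutions lie on lattices of determinant $d$, whose points can
only be counted while $d<X^2$. Degree $4$ is therefore a natural boundary.

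Irreducible cubic forms were treated by Greaves \cite{greaves}, and Daniel
\cite{daniel} reached the boundary by treating irreducible quartic forms.
Reducible forms of degrees $3$ and $4$ were studied by Browning
\cite{browning} and by la Bret\`eche and Browning \cite{bb}. More recently,
Leung and Pandey \cite{lp} have obtained a power saving for $x_1^4+x_2^4$.
In higher degree there is the work of Matthiesen \cite{matthiesen}, which
uses higher order Fourier analysis and applies to products of rational
linear forms. We know of no earlier asymptotic formula for a separable form
of degree at least $5$ with an irreducible factor of degree at least $3$.

We shall solve the problem in degree $5$ under the sole assumption that $F$
has one linear factor. The proof is completed in \S\ref{s:5}.

\begin{thm}\label{t:quintic}
Let $F\in\ZZ[x_1,x_2]$ be a quintic form with non-zero discriminant and a
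linear factor over $\QQ$. Let $n_1,\dots,n_r$ be the degrees of its
irreducible factors over $\QQ$. Then
$$
T(X;F)\sim c_FX^2(\log X)^r
$$
as $X\to\infty$, where
$$
c_F=n_1\cdots n_r\prod_p\Big(1-\frac1p\Big)^r
\int_{\ZZ_p^2}\big(1+v_p(F(\ma x))\big)\,\dd\ma x>0.
$$
\end{thm}

For example, we have
$$
\sum_{1\leq x_1,x_2\leq X}\tau(x_1^5+x_2^5)\sim cX^2(\log X)^2
$$
for a constant $c>0$. The forms $x_1(x_1^4+x_1x_2^3+x_2^4)$ and
$x_1x_2(x_1^3+2x_2^3)$ are also covered. Our method does not reach
irreducible quintics, or products of an irreducible quadratic and an
irreducible cubic, and we do not obtain an explicit error term.

All of our results rest on the height inequality conjectured by Vojta
\cite{vojta}, which is Theorem A of the preprint \cite{openai} of December
2026. We take this theorem as a black box. It is stated in \S\ref{s:2} and
used once, in Lemma \ref{lem:strata}, for integral points over $\QQ$. A
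reader who prefers not to rely on \cite{openai} may regard our theorems as
consequences of that case of Vojta's conjecture.

Theorem \ref{t:quintic} is closely tied to the divisor problem for
polynomials in one variable, which remains open in degree $3$ and above.
Browning \cite{browning} evaluated $\sum_{n\leq X}\tau(n-h)\tau(n)\tau(n+h)$
on average over $h\leq H$, when $H\geq X^{3/4+\ve}$. The exponent was lowered
to $\frac13+\ve$ by Blomer \cite{blomer}, and to $\ve$ by Matom\"aki,
Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{mrstt}. These arguments
exploit the linear factors, and we are able to dispense with them.

Let $G\in\ZZ[x_1,x_2]$ be a form of degree $g\in\{3,4\}$, with non-zero
discriminant and $G(0,1)\neq0$. Suppose that its irreducible factors over
$\QQ$ have degrees $g_1,\dots,g_s$. For $h\geq1$ put
$T_h(X)=\sum_{1\leq n\leq X}\tau(G(h,n))$ and
$$
c_h=g_1\cdots g_s\prod_p\Big(1-\frac1p\Big)^s
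\int_{\ZZ_p}\big(1+v_p(G(h,y))\big)\,\dd y.
$$

\begin{thm}\label{t:unary}
Let $X^{g/2-1}\leq H\leq X$. Then, as $X\to\infty$, we have
$$
\sum_{h\leq H}\big|T_h(X)-c_hX(\log X)^s\big|=o\big(HX(\log X)^s\big).
$$
If $h$ is restricted to primes, the sum is $o(\pi(H)X(\log X)^s)$.
\end{thm}

This is proved in \S\ref{s:6}. It gives the expected formula for
$\sum_{n\leq X}\tau(n^4+h^4)$ for almost all $h\leq X$, and it extends
Daniel's asymptotic formula to the case in which one variable is prime.

Both theorems come from a large sieve inequality. Let $f\in\ZZ[t]$ be a
separable polynomial of degree at least $2$, and let $\Delta\neq0$ be the
resultant of $f$ and $f'$. For $D,E\geq1$ let $\mcal R_f(D,E)$ be the set of
pairs of integers $(d,\nu)$ with
$$
0\leq\nu<d\leq D,\qquad \gcd(d,\Delta)=1,\qquad d\mid f(\nu),
$$
such that $\gcd(d,\ell(\nu))\leq E$ for every primitive linear factor
$\ell\in\ZZ[t]$ of $f$. The last condition is empty when $f$ has no rational
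root, and one then takes $E=1$. Write $e(x)=e^{2\pi ix}$.

\begin{thm}\label{t:sieve}
Let $\ve>0$. For any $D,E,N\geq1$ and any $a_n\in\CC$ we have
\begin{multline*}
\sum_{(d,\nu)\in\mcal R_f(D,E)}
\Big|\sum_{|n|\leq N}a_ne\Big(\frac{n\nu}{d}\Big)\Big|\\
\ll_{f,\ve} D^\ve(D+E^2)^{\frac12}(D+N)^{\frac12}
\Big(\sum_{|n|\leq N}|a_n|^2\Big)^{\frac12}.
\end{multline*}
\end{thm}

When $f$ is irreducible and $N\leq D$ this is square-root cancellation on
average over the roots, whatever the degree of $f$. For $f(t)=t^2+1$, Fouvry
and Iwaniec \cite{fi} proved a stronger mean square estimate by showing that
the fractions $\nu/d$ are well spaced. For $f(t)=t^3-2$, Welsh \cite{welsh}
obtained an analogue for the points $(\nu/d,\nu^2/d)$ in the plane.

Theorem \ref{t:sieve} occupies \S\ref{s:2} and \S\ref{s:3}. In \S\ref{s:2}
we show that the number of solutions of a Diophantine system in a box is
essentially bounded by the number of integer tangent vectors in that box.
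The passage to fibre powers used there goes back to Caporaso, Harris and
Mazur \cite{chm}, and the relation between the $abc$ conjecture and small
integer solutions of a linearised equation appears in work of Pasten
\cite{pasten}. Other counting problems have already been approached through
\cite{openai}: see \cite{conductor}, and the mean value estimate of Li and
Zhai recorded in \cite[Lemma 3.1]{zhao}. In \S\ref{s:3} we find that a
cluster of fractions $\nu/d$ produces a short vector in a lattice attached
to the lift of $\nu$ modulo $d^2$. A second appeal to \S\ref{s:2} shows that
such vectors are rare.

Implied constants may depend on $\ve$ and on the polynomials under
discussion, and the value of $\ve>0$ may change from line to line. We write
$|\ma z|=\max|z_i|$. Infinite products are taken over the primes in
increasing order, and $\ZZ_p$ has measure $1$.

\section{Theorem \ref{t:sieve}: tangent vectors}\label{s:2}

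We need the following special case of \cite[Theorem A]{openai}. The full
statement, which has a truncated counting function and allows algebraic
points, is reproduced in \cite[Theorem 2.2]{conductor}.

\begin{vojta}
Let $Y$ be a smooth, projective, geometrically integral variety over $\QQ$.
Let $\mathsf D$ be a reduced divisor on $Y$ with simple normal crossings,
let $\mathsf A$ be a big divisor, and let $\ve>0$. Then there is a proper
closed subset $Y'\subset Y$, containing $\mathsf D$, such that
$$
h_{K_Y+\mathsf D}(P)\leq N(\mathsf D,P)+\ve h_{\mathsf A}(P)+O(1)
$$
for all $P\in Y(\QQ)\setminus Y'$. Here $h$ denotes a logarithmic Weil
height, and $N(\mathsf D,P)$ is the sum of the local heights of $P$ with
respect to $\mathsf D$ over the finite places.
\end{vojta}

We first turn this into a statement about lattices.

\begin{lem}\label{lem:strata}
Any closed subset $V\subset\Aff^M_\QQ$ is a finite union of smooth,
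irreducible, locally closed subvarieties $U$ with the following property.
Let $P\in U\cap\ZZ^M$ and suppose that $\max\{1,|P_i|\}\leq R_i\leq B$ for
$1\leq i\leq M$. Then the lattice $T_PU\cap\ZZ^M$ has determinant $O_V(B)$
with respect to the Euclidean norm $(\sum_i\xi_i^2/R_i^2)^{1/2}$.
\end{lem}

\begin{proof}
By Noetherian induction it is enough to find a suitable non-empty open
subset $U$ of a given irreducible closed set $Z\subset\Aff^M_\QQ$. We may
assume that $n=\dim Z\geq1$. We may also assume that $Z$ is geometrically
integral, since otherwise its smooth locus has no rational points.

Let $\overline Z$ be the closure of $Z$ in $(\PP^1)^M$. Choose a projective
resolution $\pi:Y\to\overline Z$ for which
$\mathsf D=Y\setminus\pi^{-1}(Z)$ has simple normal crossings. Let
$\mathsf D_i$ be the pull-back of $\infty$ under the $i$th coordinate $z_i$.
Then $\mathsf A=\mathsf D_1+\dots+\mathsf D_M$ is big and has support
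$\mathsf D$. Take $U\subset Z$ to be a non-empty open set over which $\pi$
is an isomorphism, and which avoids the exceptional set in Vojta's
inequality for $\ve=1/M$. For $P$ as in the lemma we have
$N(\mathsf D,P)=O(1)$ and $h_{\mathsf A}(P)\leq M\log B+O(1)$. Hence
\begin{equation}\label{eq:height}
h_{K_Y+\mathsf D}(P)\leq\log B+O(1).
\end{equation}

Locally on $Y$ we have $z_i=u/t$, where $u$ is regular and $t$ is an
equation for $\mathsf D_i$. Thus $t\,\dd z_i=\dd u-u\,\dd t/t$ has at most
logarithmic poles along $\mathsf D$. It follows that for each
$I\subset\{1,\dots,M\}$ of size $n$, the form
$\omega_I=\bigwedge_{i\in I}\dd z_i$ is a global section of
$\mcal O(K_Y+\mathsf D+\sum_{i\in I}\mathsf D_i)$. Fix an adelic metric on
$\mcal O(K_Y+\mathsf D)$. Since global sections have bounded norm, we have
\begin{equation}\label{eq:norm}
\|\omega_I(P)\|_v\leq C_v\prod_{i\in I}\max\{1,|P_i|_v\}
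\end{equation}
at every place $v$, where $C_v$ is independent of $P$ and equals $1$ for all
but finitely many $v$.

Choose a basis of $T_PU\cap\ZZ^M$, and let $m_I$ be the maximal minors of
the resulting matrix. They have no common factor, because the lattice is
primitive. If $\omega$ is the $n$-form on $T_PU$ taking the value $1$ on
this basis, then $\omega_I(P)=m_I\omega$. So \eqref{eq:norm} gives
$\|\omega\|_p\leq C_p$ for each prime $p$, and
$|m_I|\,\|\omega\|_\infty\ll\prod_{i\in I}R_i$. On the other hand,
$$
h_{K_Y+\mathsf D}(P)=-\sum_v\log\|\omega\|_v+O(1).
$$
By \eqref{eq:height} we obtain $\|\omega\|_\infty\gg B^{-1}$, and therefore
$m_I\ll B\prod_{i\in I}R_i$ for every $I$. The lemma now follows from the
Cauchy--Binet formula.
\end{proof}

Fix polynomials $P_1,\dots,P_J\in\ZZ[\ma t,\ma z]$ in parameters
$\ma t=(t_1,\dots,t_k)$ and variables $\ma z=(z_1,\dots,z_n)$. Let $B\geq2$,
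let $1\leq B_1,\dots,B_n\leq B$, and let $\ma t\in\ZZ^k$ satisfy
$|\ma t|\leq B$. For $\lambda\geq1$ put
$$
\mcal B(\lambda)=\{\ma z\in\ZZ^n:|z_i|\leq\lambda B_i \text{ for all } i\}.
$$
By a \emph{solution} we mean a vector $\ma z\in\mcal B(1)$ with
$P_j(\ma t,\ma z)=0$ for all $j$. A \emph{tangent vector} at $\ma z$ is a
vector $\bxi\in\ZZ^n$ with $\bxi\cdot\nabla_{\ma z}P_j(\ma t,\ma z)=0$ for
all $j$. In the next two lemmas the implied constants depend only on $\ve$
and $P_1,\dots,P_J$. In particular they are uniform in $\ma t$.

\begin{lem}\label{lem:rigid}
There are $O(1)$ solutions that have no non-zero tangent vector in
$\mcal B(B^\ve)$.
\end{lem}

\begin{proof}
Let $\mcal S$ be the set of these solutions. We may assume that $B$ is
large. Fix an integer $m>k$ with $(k+1)/(m-k)<\ve$, and apply Lemma
\ref{lem:strata} to the closed set
$$
V=\{(\ma t',\ma z_1,\dots,\ma z_m)\in\Aff^{k+mn}:
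P_j(\ma t',\ma z_l)=0 \text{ for all } j,l\}.
$$
This contains $\{\ma t\}\times\mcal S^m$, on which each coordinate takes at
most $\#\mcal S$ values. Slicing by coordinate hyperplanes and using
B\'ezout's theorem, one sees that a fixed variety $U$ contains
$O((\#\mcal S)^{\dim U})$ points of such a grid. Hence, if $\#\mcal S$ is
large enough, some point $P=(\ma t,\ma z_1,\dots,\ma z_m)$ with
$\ma z_l\in\mcal S$ lies on one of the subvarieties $U$ of Lemma
\ref{lem:strata} with $\dim U\geq m$.

Give the first $k$ coordinates weight $B$, and give the $i$th coordinate of
each $\ma z_l$ weight $B_i$. In the corresponding norm,
$\Gamma=T_PU\cap\ZZ^{k+mn}$ has determinant $O(B)$. Let
$\Gamma_0\subset\Gamma$ consist of the vectors whose first $k$ coordinates
vanish. Its rank is at least $m-k$. Orthogonal projection away from the span
of $\Gamma_0$ leaves the first $k$ coordinates unchanged. It therefore maps
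$\Gamma$ onto a lattice of rank at most $k$ whose non-zero vectors have
length at least $B^{-1}$. That lattice has determinant $\gg B^{-k}$, so
$\det\Gamma_0\ll B^{k+1}$.

By Minkowski's theorem, $\Gamma_0$ contains a non-zero vector
$(\ma 0,\bxi_1,\dots,\bxi_m)$ of length $O(B^{(k+1)/(m-k)})$. Each $\bxi_l$
is a tangent vector at $\ma z_l$ and belongs to $\mcal B(B^\ve)$. At least
one of them is non-zero, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:count}
Let $K\geq1$. There are $O(KB^\ve)$ solutions that have at most $K$ tangent
vectors in $\mcal B(1)$.
\end{lem}

\begin{proof}
Let $\mcal S$ be the set of these solutions. We may assume that
$K\leq(3B)^n$ and $\ve\leq1$. Call a tangent vector \emph{short} if it lies
in $\mcal B(B^\ve)$. We cover this set by $O(B^{n\ve})$ boxes with sides
$B_1,\dots,B_n$ and take differences within each box. This shows that every
$\ma z\in\mcal S$ has at most $K'$ short tangent vectors, for an integer
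$K'\ll KB^{n\ve}$. We shall remove them by imposing a congruence.

Choose a prime $p$ with $2K'<p\leq4K'$. No non-zero short tangent vector
$\bxi$ at a point of $\mcal S$ is divisible by $p$, since otherwise the $p$
vectors $j\bxi/p$ with $1\leq j\leq p$ would all be short tangent vectors.
Hence $p\mid\ma a\cdot\bxi$ for a proportion $1/p$ of the integer vectors
$\ma a\in[0,p)^n$. By averaging, there is an $\ma a$ such that at least half
of the points of $\mcal S$ have no non-zero short tangent vector with
$p\mid\ma a\cdot\bxi$. At least $\#\mcal S/(2p)$ of these points satisfy
$$
\ma a\cdot\ma z=b+pz_0
$$
for a common integer $b\in[0,p)$ and some integer $z_0$ with
$|z_0|\leq(n+1)B$.

Adjoin this equation to the system, with $z_0$ as a new variable and
$\ma a,b,p$ as new parameters. All the quantities involved are at most
$B^A$, where $A$ depends only on $n$. A tangent vector $(\bxi,\xi_0)$ of the
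new system has $\ma a\cdot\bxi=p\xi_0$, so at the selected points it
vanishes whenever $\bxi$ is short. Lemma \ref{lem:rigid}, with $B^A$ and
$\ve/A$ in place of $B$ and $\ve$, gives $\#\mcal S\ll p\ll KB^{n\ve}$. This
suffices.
\end{proof}

\section{Theorem \ref{t:sieve}: spacing of the roots}\label{s:3}

In this section $f$ is separable of any degree $g\geq2$, and
$G(x,y)=x^gf(y/x)$. We write $\dot z$ for the component of a tangent vector
corresponding to a variable $z$. Our first application of Lemma
\ref{lem:count} is a quantitative relative of Granville's work
\cite{granville} on square-free values.

\begin{lem}\label{lem:square}
Let $Y,Z\geq1$. The number of primitive $\ma v\in\ZZ^2$ with $|\ma v|\leq Z$
and $G(\ma v)\neq0$, such that $d^2\mid G(\ma v)$ for some $d\geq Y$, is
$O(Z^\ve(1+Z^2/Y))$.
\end{lem}

\begin{proof}
By dyadic subdivision we may assume that $|\ma v|>Z/2$. Fix an integer
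$A>g/\ve$, and let $a_i$ be the product of the primes $p$ with
$v_p(G(\ma v))=i$. Then
\begin{equation}\label{eq:factor}
G(\ma v)=c\,a_1a_2^2\cdots a_A^A,
\end{equation}
where each prime factor of $c$ occurs to a power exceeding $A$. There are
$O(Z^\ve)$ choices for $c$, and $O(Z^\ve)$ ways to place the $a_i$ in dyadic
ranges $B_i/2<a_i\leq B_i$. Fix these choices and regard $c$ as a parameter.
By Lemma \ref{lem:count} it is enough to show that each of our solutions to
\eqref{eq:factor} has $O(1+Z^2/Y)$ tangent vectors with
$|\dot{\ma v}|\leq Z$ and $|\dot a_i|\leq B_i$.

The tangent equation is
\begin{equation}\label{eq:tangent}
\dot{\ma v}\cdot\nabla G(\ma v)=G(\ma v)\sum_{i=1}^A\frac{i\dot a_i}{a_i}.
\end{equation}
Let $q=|G(\ma v)|/(a_1\cdots a_A)$. Any $d$ with $d^2\mid G(\ma v)$ divides
$q$, so $q\geq Y$. Moreover $q$ divides $\dot{\ma v}\cdot\nabla G(\ma v)$,
by \eqref{eq:tangent}, and it divides
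$\ma v\cdot\nabla G(\ma v)=gG(\ma v)$. Hence $q$ divides both coordinates of
$\det(\ma v,\dot{\ma v})\nabla G(\ma v)$. As $G$ is separable and $\ma v$ is
primitive, the coordinates of $\nabla G(\ma v)$ have bounded greatest common
divisor. There are therefore $O(1+Z^2/Y)$ possible values of
$\det(\ma v,\dot{\ma v})$. Each value determines $\dot{\ma v}$ modulo
$\ZZ\ma v$, and so arises from $O(1)$ vectors $\dot{\ma v}$. Finally the
$a_i$ are pairwise coprime. Thus, once $\dot{\ma v}$ is given,
\eqref{eq:tangent} determines $i\dot a_i$ modulo $a_i$, leaving $O(1)$
choices for each $\dot a_i$.
\end{proof}

Now let $D\geq1$ be a power of $2$, and let $\mcal R$ be the set of
$(d,\nu)\in\mcal R_f(2D,E)$ with $D\leq d<2D$. It suffices to prove Theorem
\ref{t:sieve} for the sum over $\mcal R$. By Hensel's lemma each $d$ occurs
with $O(D^\ve)$ roots $\nu$, and each $\nu$ lifts to a unique root
$\tilde\nu$ of $f$ modulo $d^2$. Define
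$$
\mathsf\Lambda(d,\nu)=\{(x,y)\in\ZZ^2:y\equiv\tilde\nu x\ (\mathrm{mod}\ d^2)\},
$$
a lattice of determinant $d^2$. Let $\lambda(d,\nu)$ be the least value of
$|\ma v|$ for a non-zero vector $\ma v$ in it, and put
$$
K(d,\nu)=\max\{1,D/\lambda(d,\nu)\}.
$$
The next result shows that $K(d,\nu)$ controls the clustering of the
fractions $\nu/d$.

\begin{lem}\label{lem:cluster}
Let $K\geq1$ and let $a\in[0,D)$ be an integer. There are $O(KD^\ve)$ pairs
$(d,\nu)\in\mcal R$ with
$$
K(d,\nu)\leq K,\qquad \frac aD\leq\frac\nu d<\frac{a+1}{D}.
$$
\end{lem}

\begin{proof}
Each pair gives a solution $(d,\nu,m,u)$ of the system
$$
f(\nu)=dm,\qquad u=D\nu-ad,
$$
with parameters $a,D$, where $0\leq d,\nu,u\leq2D$ and $m\ll D^{g-1}$.
Consider a tangent vector with $|\dot d|,|\dot u|\leq2D$. It satisfies
$$
f'(\nu)\dot\nu=m\dot d+d\dot m,\qquad \dot u=D\dot\nu-a\dot d,
$$
and so it is determined by
$$
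\ma v=(\dot d,\ \nu\dot d-d\dot\nu).
$$
Since $D(\nu\dot d-d\dot\nu)=u\dot d-d\dot u$, we have $|\ma v|\leq8D$.

Write $\tilde\nu=\nu+d\mu$. Then $m\equiv-\mu f'(\nu)\pmod d$, and $f'(\nu)$
is coprime to $d$. The first tangent equation now gives
$\dot\nu\equiv-\mu\dot d\pmod d$, which says that
$\ma v\in\mathsf\Lambda(d,\nu)$. The second successive minimum of this
lattice is $\gg D$, so it has $O(K(d,\nu))$ points with $|\ma v|\leq8D$. The
result follows from Lemma \ref{lem:count}.
\end{proof}

\begin{lem}\label{lem:rare}
Let $K\geq1$. There are $O(D^\ve(D+E^2)/K)$ pairs $(d,\nu)\in\mcal R$ with
$K(d,\nu)\geq K$.
\end{lem}

\begin{proof}
As $\#\mcal R\ll D^{1+\ve}$, we may assume that $K>\max\{1,E^2/D\}$. Then
$\mathsf\Lambda(d,\nu)$ contains a vector $k\ma v$, where $k\geq1$, the
vector $\ma v=(x,y)$ is primitive, and $k|\ma v|\leq D/K$. The integer
$q=d^2/\gcd(k,d^2)$ divides $y-\tilde\nu x$, and hence it divides
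$G(\ma v)$.

Suppose that $G(\ma v)=0$. Then $\ell(t)=xt-y$ is a primitive linear factor
of $f$. Any prime $p\mid q$ divides $\ell(\nu)$. Since $\nu$ is a simple
root of $f$ modulo $p$, the whole $p$-part of $d$ divides $\ell(\nu)$. Thus
$q\leq\gcd(d,\ell(\nu))^2\leq E^2$. But then $k\geq d^2/q\geq D^2/E^2>D/K$,
which is impossible.

Hence $G(\ma v)\neq0$. Put $d'=d/\gcd(d,k)$, so that $d'\geq D/k$ and
$d'^2\mid q\mid G(\ma v)$. By the divisor bound, each choice of $k$ and
$\ma v$ comes from $O(D^\ve)$ pairs $(d,\nu)$. Lemma \ref{lem:square} now
bounds the number of pairs by
$$
\ll D^\ve\sum_{k\leq D/K}\Big(1+\Big(\frac{D}{kK}\Big)^2\frac kD\Big)
\ll\frac{D^{1+2\ve}}{K}. \qedhere
$$
\end{proof}

We can now finish the proof of Theorem \ref{t:sieve}. Put
$S(\alpha)=\sum_{|n|\leq N}a_ne(n\alpha)$. Let $K\leq D$ be a power of $2$,
and let $\mcal R_K$ be the part of $\mcal R$ on which $K\leq K(d,\nu)<2K$.
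By Lemma \ref{lem:cluster} we can split $\mcal R_K$ into $O(KD^\ve)$ sets,
in each of which the fractions $\nu/d$ are at least $1/D$ apart modulo $1$.
The classical large sieve gives
$$
\sum_{(d,\nu)\in\mcal R_K}|S(\nu/d)|^2\ll KD^\ve(D+N)\sum_{|n|\leq N}|a_n|^2.
$$
Lemma \ref{lem:rare} gives $\#\mcal R_K\ll D^\ve(D+E^2)/K$. The factors of
$K$ cancel when we apply Cauchy's inequality, and the theorem follows on
summing over the $O(\log 2D)$ values of $K$.

\section{An auxiliary sum}\label{s:4}

Let $G$ be as in Theorem \ref{t:unary}. Write $G=G_1\cdots G_s$, where
$G_i\in\ZZ[x_1,x_2]$ has degree $g_i$ and is irreducible over $\QQ$. Put
$f(t)=G(1,t)$ and $f_i(t)=G_i(1,t)$. The resultant $\Delta$ of $f$ and $f'$
is divisible by $G(0,1)$. If $\rho_i(d)$ is the number of roots of $f_i$
modulo $d$, the prime ideal theorem gives
\begin{equation}\label{eq:pit}
\sum_{p\leq x}\frac{\rho_i(p)}{p}=\log\log x+C_i+O\big((\log x)^{-2}\big)
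\end{equation}
for a constant $C_i$.

Fix $\kappa\in\{0,1\}$. For an integer $h\geq1$ and an interval $I$ we shall
estimate
$$
S(h,I)=\sum_{n\in I}\tau(h^\kappa G(h,n)).
$$
To describe the main term, put
$$
\phi_p(y)=\frac{1+v_p(h^\kappa G(h,y))}{1+v_p(h^\kappa)},\qquad
\sigma_p(h)=\Big(1-\frac1p\Big)^s\int_{\ZZ_p}\phi_p(y)\,\dd y,
$$
and
$$
c(h)=g_1\cdots g_s\,\tau(h^\kappa)\prod_p\sigma_p(h).
$$
Thus $c(h)=c_h$ when $\kappa=0$. We have $1\leq\phi_p(y)\leq1+v_p(G(h,y))$.
The polynomial $G(h,y)$ has fixed leading coefficient and degree at most $4$
in $y$. Counting its roots modulo $p$, and factorising it over
$\overline\QQ_p$, we find that
\begin{equation}\label{eq:meas}
\meas\{y\in\ZZ_p:p^j\mid G(h,y)\}\ll\min\{p^{-1},p^{-j/4}\}
\end{equation}
for $j\geq1$, uniformly in $h$. Consequently
\begin{equation}\label{eq:sigma}
(1-1/p)^s\leq\sigma_p(h)\leq1+O(1/p).
\end{equation}
When $p\nmid h\Delta$, Hensel's lemma gives
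\begin{equation}\label{eq:good}
\sigma_p(h)=\Big(1-\frac1p\Big)^s
\Big(1+\frac{\rho_1(p)+\dots+\rho_s(p)}{p-1}\Big).
\end{equation}
So the product defining $c(h)$ converges to a positive number, by
\eqref{eq:pit}. Finally let
$$
\psi(h)=\prod_{p\mid h}\Big(1-\frac1p\Big)^{-1},\qquad
\theta_w(h)=\sum_{p\mid h,\ p>w}\frac1p.
$$
From now on $A$ denotes a constant depending only on $G$, which may be
enlarged as we proceed. Our goal in this section is the following result.

\begin{lem}\label{lem:main}
Let $0<\eta<\frac14$, let $w$ be an integer which is large in terms of $\eta$
and $G$, and let $X$ be large in terms of $\eta$, $w$ and $G$. Suppose that
$X^{g/2-1}\leq H\leq X$. Then, for all but $O_{\eta,w}(HX^{-\eta^2/6})$
positive integers $h\leq H$, we have
$$
S(h,I)=c(h)|I|(\log X)^s
+O\big(\tau(h^\kappa)\psi(h)^A(\eta+\theta_w(h))X(\log X)^s\big)
$$
for every interval $I\subset[-X,X]$. The implied constant in this formula
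depends only on $G$.
\end{lem}

Put $\gamma=\eta^2$ and $W=\prod_{p\leq w}p^w$, where we assume that
$w>\max\{|\Delta|,\eta^{-1}\}$. Let $0\leq\nu<d$, with $d\mid f(\nu)$ and
$\gcd(d,W)=1$. Then the integers $d_i=\gcd(d,f_i(\nu))$ are pairwise coprime
and have product $d$. Let $\mcal D$ be the set of such pairs $(d,\nu)$ with
$$
d_i\leq X^{g_i/2-\gamma}\qquad(1\leq i\leq s),
$$
and define
$$
\tau^\flat(h,n)=\#\{(d,\nu)\in\mcal D:n\equiv\nu h\ (\mathrm{mod}\ d)\},
\qquad M=\sum_{(d,\nu)\in\mcal D}\frac1d.
$$
Theorem \ref{t:sieve} enters through a level of distribution estimate for
$\tau^\flat$. Its derivation from the large sieve follows Fouvry and Iwaniec
\cite{fi}.

\begin{lem}\label{lem:level}
Let $\Psi$ be a smooth, compactly supported function on $\RR$, with Fourier
transform $\widehat\Psi$, and let $b\in\ZZ$. Then
$$
\sum_{h\leq H}\Big|\sum_{n\equiv b\ (\mathrm{mod}\ W)}
\Psi\Big(\frac nX\Big)\tau^\flat(h,n)-\frac{\widehat\Psi(0)XM}{W}\Big|
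\ll_{\Psi,\gamma,w}HX^{1-\gamma/3}.
$$
\end{lem}

\begin{proof}
Constants in this proof may depend on $\Psi,\gamma$ and $w$. Replace the
absolute values by coefficients $a_h$ of modulus $1$. For
$(d,\nu)\in\mcal D$ choose $\mu\in[0,d)$ with $W\mu\equiv\nu\pmod d$, and
$\bar d$ with $d\bar d\equiv1\pmod W$. Poisson summation gives
$$
\sum_{\substack{n\equiv b\ (\mathrm{mod}\ W)\\ n\equiv\nu h\ (\mathrm{mod}\ d)}}
\Psi\Big(\frac nX\Big)
=\frac{X}{dW}\sum_{k\in\ZZ}\widehat\Psi\Big(\frac{kX}{dW}\Big)
e\Big(\frac{kb\bar d}{W}\Big)e\Big(\frac{hk\mu}{d}\Big).
$$
The terms with $k=0$ produce the main term.

For the remaining terms, restrict $d$ to a range $D/2<d\leq D$, with
$D\ll X^{g/2-\gamma}$, and to a residue class modulo $W$. This fixes
$\bar d$. The terms with $|k|>K=DX^{\ve-1}$ contribute $O(1)$ in total, so we
may assume that $K\geq1$. To separate $d$ from $k$ we use
$$
\frac{X}{dW}\widehat\Psi\Big(\frac{kX}{dW}\Big)
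=\int_\RR\Psi\Big(\frac{udW}{X}\Big)e(-ku)\,\dd u,
$$
in which the integrand vanishes unless $u\ll X/D$. The contribution under
consideration is therefore
$$
\ll\frac XD\sup_{u\in\RR}\sum_{(d,\mu)}
\Big|\sum_{0<|m|\leq HK}b_m(u)e\Big(\frac{m\mu}{d}\Big)\Big|,
$$
where
$$
b_m(u)=\sum_{\substack{hk=m\\ 1\leq h\leq H,\ |k|\leq K}}
a_he\Big(\frac{kb\bar d}{W}-ku\Big)\ll X^\ve.
$$
The pairs $(d,\mu)$ belong to $\mcal R_{f^*}(D,X^{1/2})$, where
$f^*(t)=f(Wt)$. Since $HK\leq DX^\ve$, Theorem \ref{t:sieve} bounds our
contribution by
$$
\ll X^{\ve}\,\frac XD\,(D+X)^{\frac12}D^{\frac12}\Big(\frac{HD}{X}\Big)^{\frac12}
=X^\ve(HX)^{\frac12}(D+X)^{\frac12}.
$$
Here $D+X\ll X^{g/2-\gamma}\leq HX^{1-\gamma}$. The lemma follows on summing
over the dyadic ranges and the residue classes.
\end{proof}

To compare $\tau$ with $\tau^\flat$ we need an upper bound that is uniform
in $h$. We extend multiplicative functions to $\ZZ$ in the same way as
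$\tau$.

\begin{lem}\label{lem:upper}
Let $u_1,\dots,u_s$ be multiplicative functions with $0\leq u_i\leq\tau^3$.
Uniformly in these functions and in $1\leq h\leq Y$, we have
$$
\sum_{|n|\leq Y}\prod_{i=1}^su_i(G_i(h,n))
\ll\psi(h)^AY\exp\Big(\sum_{i=1}^s\sum_{p\leq Y}
\frac{\rho_i(p)(u_i(p)-1)}{p}\Big).
$$
\end{lem}

\begin{proof}
We use the following case of Henriot's theorem
\cite[Corollary 2 and the preceding remark]{henriot}. Let
$Q_1,\dots,Q_s\in\ZZ[t]$ be primitive, irreducible and pairwise coprime.
Suppose that their product $Q$ has degree $g$, leading coefficient $a$ and
discriminant $\delta$, and let $\|Q\|$ be the sum of the moduli of its
coefficients. Then, for $x\geq C\|Q\|^{1/10}$,
$$
\sum_{x<n\leq2x}\prod_{i}u_i(Q_i(n))
\ll\psi(|a\delta|)^{C}x\exp\Big(\sum_{i}\sum_{p\leq x}
\frac{\rho_{Q_i}(p)(u_i(p)-1)}{p}\Big).
$$
Here $\rho_{Q_i}(p)$ counts the roots of $Q_i$ modulo $p$, and both $C$ and
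the implied constant depend only on $g$.

We take $Q_i$ to be the primitive part of $G_i(h,\pm t)$. The contents divide
$\Delta$, and can be removed at bounded cost once each $u_i$ has been
increased to $\tau^3$ at the powers of primes dividing $\Delta$. Every prime
factor of $a\delta$ divides $h\Delta$, and $\rho_{Q_i}(p)=\rho_i(p)$ when
$p\nmid h\Delta$. As $\|Q\|\ll Y^4$, dyadic summation handles
$|n|>Y^{1/2}$ when $Y$ is large. The other $n$ contribute $O(Y^{1/2+\ve})$,
which is acceptable, and the case of bounded $Y$ is trivial.
\end{proof}

Let $\Phi(n)=\prod_{p\leq w}\phi_p(n)$ if $v_p(G(h,n))<w$ for all $p\leq w$,
and let $\Phi(n)=0$ otherwise. This function depends on $h$. It has period
$W$ and satisfies $0\leq\Phi(n)\leq w^w$.

\begin{lem}\label{lem:trunc}
For $1\leq h\leq X$, and $X$ large in terms of $\eta$ and $w$, we have
$$
\sum_{|n|\leq X}\Big|\frac{\tau(h^\kappa G(h,n))}{\tau(h^\kappa)}
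-2^s\Phi(n)\tau^\flat(h,n)\Big|
\ll\psi(h)^A(\eta+\theta_w(h))X(\log X)^s,
$$
with an implied constant depending only on $G$.
\end{lem}

\begin{proof}
Write $\mcal U=\psi(h)^AX(\log X)^s$. Both terms in the summand vanish when
$G(h,n)=0$. Otherwise Hensel's lemma shows that
$$
\tau^\flat(h,n)\leq\prod_{p>w}\Big(1+\sum_{\alpha\in\ZZ_p:\ f(\alpha)=0}
v_p(n-\alpha h)\Big)\leq\prod_{p>w}\big(1+v_p(G(h,n))\big).
$$
So the summand is always $O(\tau(G(h,n)))$, and
$\tau(G(h,n))\leq\prod_i\tau(G_i(h,n))$. This allows us to discard three
classes of $n$.

First suppose that $p\mid\gcd(h,n)$ for some $p>w$. Then
$\tau(G(h,n))\leq5\tau(G(h/p,n/p))$. By \eqref{eq:pit} and Lemma
\ref{lem:upper}, with $Y=X/p$, these $n$ contribute $O(\theta_w(h)\mcal U)$.

Next suppose that $p^w\mid G(h,n)$ for some $p\leq w$. Then
$\prod_i(1+v_p(G_i(h,n)))^2\geq w^2$. Lemma \ref{lem:upper}, with
$u_i(m)=\tau(m)(1+v_p(m))^2$, shows that each $p$ contributes
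$O(w^{-2}\mcal U)$. The total is $O(\eta\,\mcal U)$.

Thirdly suppose that $|G_i(h,n)|<X^{g_i-\gamma/2}$ for some $i$. Then
$|n-\alpha h|<X^{1-\gamma/8}$ for a complex root $\alpha$ of $f$. By the
divisor bound these $n$ contribute $O_\gamma(X^{1-\gamma/9})$.

For the remaining $n$, let $m_i$ be the largest divisor of $G_i(h,n)$ that is
coprime to $W$. Then
$$
X^{g_i-\gamma}\leq m_i\leq X^{g_i+\gamma}.
$$
The $m_i$ are coprime to $h$, since a common prime factor would divide
$G(0,1)n^g$ and hence $n$. As they are coprime to $\Delta$, they are also
pairwise coprime. Each divisor $d$ of $m_1\cdots m_s$ determines a unique
root $\nu$ with $n\equiv\nu h\pmod d$. It follows that
$$
\frac{\tau(h^\kappa G(h,n))}{\tau(h^\kappa)}=\Phi(n)\prod_{i}\tau(m_i),\qquad
\tau^\flat(h,n)=\prod_{i}\#\{d\mid m_i:d\leq X^{g_i/2-\gamma}\}.
$$
Pairing $d$ with $m_i/d$, we obtain
$$
0\leq\prod_i\tau(m_i)-2^s\tau^\flat(h,n)
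\leq\sum_iN_i\prod_{j\neq i}\tau(m_j),
$$
where $N_i$ counts the divisors of $m_i$ between $X^{g_i/2-\gamma}$ and
$X^{g_i/2+2\gamma}$.

We bound $N_i$ by Fourier analysis, as in work of Hooley \cite{hooley}. Let
$L=3\gamma\log X$. The Fej\'er kernel
$L\int_{-1/L}^{1/L}(1-L|t|)e^{\mathrm{i}ty}\,\dd t$ is non-negative, and is
$\gg1$ for $|y|\leq L$. Hence
$$
N_i\ll L\int_{-1/L}^{1/L}\Big|\sum_{d\mid m_i}d^{\mathrm{i}t}\Big|\,\dd t.
$$
Since $\Phi(n)\leq\prod_j\prod_{p\leq w}(1+v_p(G_j(h,n)))$, we are led to
apply Lemma \ref{lem:upper} with $u_j=\tau$ for $j\neq i$ and
$$
u_i(m)=\prod_{p\leq w}(1+v_p(m))\cdot
\Big|\sum_{d\mid m,\ \gcd(d,W)=1}d^{\mathrm{i}t}\Big|.
$$
For $p>w$ we have
$u_i(p)=|1+p^{\mathrm{i}t}|\leq2-\frac12(1-\cos(t\log p))$. Let
$0<|t|\leq1/L$. We may assume that $e^{1/|t|}\geq w$. Retaining only the
primes $p>e^{1/|t|}$, we deduce from \eqref{eq:pit} and partial summation
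that
$$
\sum_{w<p\leq X}\frac{\rho_i(p)(1-\cos(t\log p))}{p}\geq\log(|t|\log X)-O(1).
$$
The remaining $n$ therefore contribute
$$
\ll\mcal UL\int_{-1/L}^{1/L}\frac{\dd t}{(|t|\log X)^{1/2}}
\ll\gamma^{1/2}\,\mcal U=\eta\,\mcal U,
$$
as required.
\end{proof}

It remains to assemble the proof of Lemma \ref{lem:main}. Choose a finite
family of smooth, compactly supported functions, depending only on $\eta$,
with the following property. For each interval $J\subset[-1,1]$ the family
contains $\Psi^-$ and $\Psi^+$ with $\Psi^-\leq\ma 1_J\leq\Psi^+$ and
$\int(\Psi^+-\Psi^-)\leq\eta$. Apply Lemma \ref{lem:level} to each function
in the family and each class $b$ modulo $W$. Outside a set of
$O_{\eta,w}(HX^{-\gamma/6})$ values of $h$, all the differences occurring
there are at most $X^{1-\gamma/6}$ in modulus. For such $h$ the
non-negativity of $\Phi\tau^\flat$ gives
\begin{equation}\label{eq:flat}
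\sum_{n\in I}\Phi(n)\tau^\flat(h,n)
=\big(|I|+O(\eta X)\big)M\overline\Phi+O_w(X^{1-\gamma/6})
\end{equation}
for all intervals $I\subset[-X,X]$, where $\overline\Phi$ is the mean of
$\Phi$ over a period.

By the Chinese remainder theorem, $M$ is the sum of $\prod_i\rho_i(d_i)/d_i$
over pairwise coprime $d_i\leq X^{g_i/2-\gamma}$ that are coprime to $W$. In
the sum without the pairwise condition, the terms in which a prime $p>w$
divides two of the $d_i$ make up a proportion $O(p^{-2})$. Dropping the
condition therefore changes $M$ by a factor $1+O(1/w)$. The Dirichlet series
of $\rho_i$ is the Dedekind zeta function of $\QQ[t]/(f_i)$, multiplied by
an Euler product that converges absolutely to the right of $\frac12$. Hence
$$
\sum_{\substack{d\leq Y\\ \gcd(d,W)=1}}\frac{\rho_i(d)}{d}
\sim(\log Y)\prod_{p\leq w}\Big(1-\frac1p\Big)
\prod_{p>w}\Big(1-\frac1p\Big)\Big(1+\frac{\rho_i(p)}{p-1}\Big)
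$$
as $Y\to\infty$. By \eqref{eq:pit}, the last product is $1+O(\eta)$ when $w$
is large. Thus
$$
2^sM=(1+O(\eta))\,g_1\cdots g_s(\log X)^s\prod_{p\leq w}\Big(1-\frac1p\Big)^s.
$$
By \eqref{eq:meas}, the condition $v_p(G(h,y))<w$ alters
$\int_{\ZZ_p}\phi_p$ by a factor $1+O(w^{-2})$. It follows that
\begin{equation}\label{eq:MPhi}
2^sM\overline\Phi=(1+O(\eta))\,g_1\cdots g_s(\log X)^s
\prod_{p\leq w}\sigma_p(h).
\end{equation}
Finally, \eqref{eq:pit}, \eqref{eq:sigma} and \eqref{eq:good} show that
$\prod_{p\leq w}\sigma_p(h)\ll\psi(h)^A$, and that for large $w$
$$
\prod_{p>w}\sigma_p(h)=(1+O(\eta))e^{O(\theta_w(h))}
=1+O\big(\psi(h)^A(\eta+\theta_w(h))\big).
$$
Here we have used the inequality $e^{\theta_w(h)}\leq\psi(h)$. These bounds
allow us to complete the product in \eqref{eq:MPhi}. Inserting the result
into \eqref{eq:flat} and applying Lemma \ref{lem:trunc}, we obtain Lemma
\ref{lem:main}.

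\section{Evaluation of $T(X;F)$}\label{s:5}

We now prove Theorem \ref{t:quintic}. After a change of variables in
$\mathrm{GL}_2(\ZZ)$, which does not affect $c_F$, the form $F$ becomes
$x_1G(x_1,x_2)$. Here $G$ is a separable quartic form, and $G(0,1)\neq0$
because $F$ is separable. We use \S\ref{s:4} with $\kappa=1$, $g=4$ and
$s=r-1$. The square $(0,1]^2$ becomes a parallelogram
$\mcal P\subset[-C,C]^2$ of area $1$, for some $C\geq1$, and
$$
T(X;F)=\sum_{(h,n)\in\ZZ^2\cap X\mcal P}\tau(hG(h,n)).
$$
The terms with $h=0$ vanish. Those with $h<0$ are handled by changing the
signs of $h$ and $n$.

Apply Lemma \ref{lem:main} with both $X$ and $H$ replaced by $CX$. Since
$S(h,I)\ll X^{1+\ve}$ and $c(h)\ll X^\ve$, the exceptional $h$ contribute
$o(X^2)$. For $\kappa\in\{0,1\}$ and $H\geq1$ we have the standard bound
\begin{equation}\label{eq:mean1}
\sum_{h\leq H}\tau(h^\kappa)\psi(h)^A\ll H(\log 2H)^\kappa.
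\end{equation}
On writing $h=ph'$ it yields
\begin{equation}\label{eq:mean2}
\sum_{h\leq H}\tau(h^\kappa)\psi(h)^A\theta_w(h)
\ll\sum_{p>w}\frac{H(\log 2H)^\kappa}{p^2}\ll\eta H(\log 2H)^\kappa.
\end{equation}
Let $\omega(u)$ be the length of the interval $\{y:(u,y)\in\mcal P\}$. We
conclude that
\begin{equation}\label{eq:T}
T(X;F)=X(\log CX)^s\sum_{h\neq0}c(|h|)\,\omega\Big(\frac hX\Big)
+O\big(\eta X^2(\log X)^r\big)
\end{equation}
once $X$ is large in terms of $\eta$.

To evaluate the sum over $h$, note that $c(h)=g_1\cdots g_s\prod_p\beta_p(h)$,
where
$$
\beta_p(h)=\Big(1-\frac1p\Big)^s
\int_{\ZZ_p}\big(1+v_p(hG(h,y))\big)\,\dd y.
$$
By homogeneity $\beta_p(h)$ depends only on $v_p(h)$. Hence $c(h)/c(1)$ is
multiplicative, and by \eqref{eq:sigma} its value at $p^j$ is
$(j+1)(1+O(1/p))$. It can therefore be written as $\tau*u$, where
$u(p^j)\ll j/p$ for $j\geq1$. In particular $\sum_m|u(m)|m^{-1/2}$
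converges, and so
$$
\sum_{h\leq H}c(h)\sim c(1)H(\log H)\prod_p\Big(1-\frac1p\Big)^2
\sum_{j\geq0}\frac{\beta_p(p^j)}{p^j\beta_p(1)}.
$$
Moreover,
$$
\Big(1-\frac1p\Big)\sum_{j\geq0}\frac{\beta_p(p^j)}{p^j}
=\Big(1-\frac1p\Big)^s\int_{\ZZ_p^2}\big(1+v_p(x_1G(\ma x))\big)\,\dd\ma x.
$$
This shows that the product defining $c_F$ converges to a positive number,
and that $\sum_{h\leq H}c(h)\sim c_FH\log H$.

The function $\omega$ is piecewise linear and compactly supported, with
integral $1$. By partial summation, the sum over $h$ in \eqref{eq:T} is
asymptotic to $c_FX\log X$. Since $\eta$ is arbitrary, Theorem
\ref{t:quintic} follows.

\section{Polynomials in one variable on average}\label{s:6}

To prove Theorem \ref{t:unary} we apply Lemma \ref{lem:main} with $\kappa=0$
and $I=(0,X]$, so that $S(h,I)=T_h(X)$ and $c(h)=c_h$. By the divisor bound,
the exceptional $h$ contribute $O_{\eta,w}(HX^{1-\eta^2/7})$ to the sum in
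the theorem. This is $o(\pi(H)X)$. By \eqref{eq:mean1} and \eqref{eq:mean2},
the remaining $h$ contribute $O(\eta HX(\log X)^s)$.

If $h$ is prime, then $\psi(h)\leq2$ and $\theta_w(h)\leq\eta$. The
non-exceptional primes therefore contribute $O(\eta\,\pi(H)X(\log X)^s)$.
Both assertions of Theorem \ref{t:unary} follow on letting first
$X\to\infty$ and then $\eta\to0$.

\begin{thebibliography}{99}

\bibitem{blomer}
V. Blomer, On triple correlations of divisor functions.
{\em Bull. London Math. Soc.} {\bf 49} (2017), 10--22.

\bibitem{bb}
R. de la Bret\`eche and T.D. Browning, Le probl\`eme des diviseurs pour des
formes binaires de degr\'e $4$.
{\em J. reine angew. Math.} {\bf 646} (2010), 1--44.

\bibitem{browning}
T.D. Browning, The divisor problem for binary cubic forms.
{\em J. Th\'eor. Nombres Bordeaux} {\bf 23} (2011), 579--602.

\bibitem{chm}
L. Caporaso, J. Harris and B. Mazur, Uniformity of rational points.
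{\em J. Amer. Math. Soc.} {\bf 10} (1997), 1--35.

\bibitem{conductor}
{\em Counting elliptic curves over $\QQ$ by conductor}.
Preprint, 2026, arXiv:2612.24983.

\bibitem{daniel}
S. Daniel, On the divisor-sum problem for binary forms.
{\em J. reine angew. Math.} {\bf 507} (1999), 107--129.

\bibitem{fi}
\'E. Fouvry and H. Iwaniec, Gaussian primes.
{\em Acta Arith.} {\bf 79} (1997), 249--287.

\bibitem{granville}
A. Granville, $ABC$ allows us to count squarefrees.
{\em Internat. Math. Res. Notices} (1998), 991--1009.

\bibitem{greaves}
G. Greaves, On the divisor-sum problem for binary cubic forms.
{\em Acta Arith.} {\bf 17} (1970), 1--28.

\bibitem{henriot}
K. Henriot, Nair--Tenenbaum bounds uniform with respect to the discriminant.
{\em Math. Proc. Cambridge Philos. Soc.} {\bf 152} (2012), 405--424.
Erratum, {\em ibid.} {\bf 157} (2014), 375--377.

\bibitem{hooley}
C. Hooley, On a new technique and its applications to the theory of numbers.
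{\em Proc. London Math. Soc.} {\bf 38} (1979), 115--151.

\bibitem{lp}
W.H. Leung and M. Pandey, The divisor function along sums of two
biquadrates. Preprint, 2026, arXiv:2601.11392.

\bibitem{mrstt}
K. Matom\"aki, M. Radziwi\l\l, X. Shao, T. Tao and J. Ter\"av\"ainen, Higher
uniformity of arithmetic functions in short intervals II. Almost all
intervals. arXiv:2411.05770.

\bibitem{matthiesen}
L. Matthiesen, Correlations of the divisor function.
{\em Proc. London Math. Soc.} {\bf 104} (2012), 827--858.

\bibitem{openai}
OpenAI, The $abc$ conjecture. Preprint, 11 December 2026.

\bibitem{pasten}
H. Pasten, Arithmetic derivatives through geometry of numbers.
{\em Canad. Math. Bull.} {\bf 65} (2022), 906--923.

\bibitem{vojta}
P. Vojta, A more general $abc$ conjecture.
{\em Internat. Math. Res. Notices} (1998), 1103--1116.

\bibitem{welsh}
M.C. Welsh, Spacing and a large sieve type inequality for roots of a cubic
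congruence. Preprint, 2018, arXiv:1809.05211.

\bibitem{zhao}
X. Zhao, Points of bounded height on a diagonal cubic bundle with seven
terms. Preprint, 2026, arXiv:2612.27014.

\end{thebibliography}

\end{document}
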